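\documentclass[a4paper,11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{fact}[theorem]{Fact}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\Z}{\mathbb Z}
\newcommand{\cA}{\mathcal A}
\newcommand{\cD}{\mathcal D}
\newcommand{\cK}{\mathcal K}
\newcommand{\cP}{\mathcal P}
\newcommand{\hH}{\widehat H}

\begin{document}

\title{On the Elementary Theory of a Free Product}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that the first order theory of a free product of two groups can be computed from the theories of the factors. In particular, a free product of groups with decidable theories has a decidable theory. Predicates for subgroups of finite index are allowed. As a corollary, $PSL_2(\Z)$, $SL_2(\Z)$ and the braid group $B_3$ have decidable theories. The proof does not rely on the solution of Tarski's problem, and it specializes to a new one.
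\end{abstract}

\section{Introduction}

The generic type of the free group is realized by the elements of a basis \cite{Pil08}, and the results of \cite{Skl11} come from recognizing which words belong to a basis. Underneath lies the solution of Tarski's problem by Sela \cite{Sel06} and by Kharlampovich and Myasnikov \cite{KM06}. The latter authors also proved that the theory of the free group is decidable.

In this paper we show that, as far as a single formula can tell, most of a long word can be traded for new basis elements. We use this to carry decidability from free groups to arbitrary free products.

Fix a finite group $D$. A \emph{coloured group} is a group with a homomorphism $\chi$ to $D$. Its language has a predicate $\chi(x)=d$ for each $d\in D$. For $D=1$ this is just a group. A free product of coloured groups is coloured in the obvious way.

\begin{theorem}\label{Main}
There is an algorithm which takes a formula $\phi(\bar x,\bar y)$ and returns a Boolean combination $\phi^*$ of formulas $\alpha_i(\bar x)$ and $\beta_j(\bar y)$ with the following property. For all coloured groups $A,B$ and all tuples $\bar a$ in $A$ and $\bar b$ in $B$, we have $A*B\models\phi(\bar a,\bar b)$ if and only if $\phi^*$ is true when the $\alpha_i(\bar a)$ are evaluated in $A$ and the $\beta_j(\bar b)$ in $B$.
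\end{theorem}

\begin{corollary}\label{Dec}
\begin{itemize}
\item[(i)] A free product of finitely many groups with decidable theories has a decidable theory.
\item[(ii)] A free product of finitely many finite or cyclic groups has a decidable theory, even with predicates for finitely many subgroups of finite index.
\item[(iii)] $PSL_2(\Z)$, $SL_2(\Z)$, $B_3$ and all torus knot groups have decidable theories.
\end{itemize}
\end{corollary}

For direct products the analogue of Theorem \ref{Main} is part of the theorem of Feferman and Vaught \cite{FV59}. For free products, Sela \cite{Sel10} answered a question of Vaught by showing that the theory of $A*B$ depends only on the theories of $A$ and $B$. That work reduces sentences to the factors, but does not give an algorithm.

Decidability was known for the existential and positive theories of free products, under suitable hypotheses on the factors \cite{DL04}, and for the existential theories of virtually free and hyperbolic groups \cite{DG10}. The full theory of a torsion-free hyperbolic group is treated in \cite{KM13}. To our knowledge Corollary \ref{Dec} is new already for $PSL_2(\Z)=\Z/2*\Z/3$. None of these results is used below. We do not treat general amalgams over finite subgroups, and we give no bound on the running time.

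In the remainder of this section we fix some background. In section \ref{Trade} we prove the criterion for trading words for basis elements. In section \ref{Width} we deduce that a shortest solution of any formula is built, at every scale, from boundedly many blocks. In section \ref{Codes} we show that quantification over such elements is decidable.

Several ideas are borrowed. Replacing pieces of a word by letters goes back to Merzlyakov \cite{Mer66}. The extension argument of section \ref{Trade} follows the pattern of Shelah and Spencer \cite{SS88}, with closed chains in the role of Sela's bound on rigid solutions \cite{Sel05}. Condition (N2) below is modelled on canonical representatives \cite{RS95}. That shortest solutions of word equations are compressible is due to Plandowski and Rytter \cite{PR98}. Our levels are a variant of locally consistent parsing \cite{MSU97} and of Je\.z's recompression \cite{Jez16,DJP16}.

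\subsection{Free Products}

All groups from now on are coloured, and automorphisms preserve colours. A set $X$ of coloured letters is \emph{rich} if it is countable and has infinitely many letters of each colour. If $X\subseteq X'$ are rich then $G*F(X)\prec G*F(X')$, because any finite subset of $X$ is fixed by an isomorphism over $G$ between the two groups.

Let $\Sigma$ be a set of letters with an involution $s\mapsto s^{-1}$, which may have fixed points. We identify $W=\langle\Sigma\mid ss^{-1}=1\rangle$ with the set of reduced words.

\begin{definition}
A \emph{normal form} on $G$ with constant $\delta$ consists of such a $\Sigma$, a homomorphism $\pi:W\to G$, and a set of reduced words, called \emph{normal}, such that:
\begin{itemize}
\item[(N1)] letters are normal, subwords and inverses of normal words are normal, and every $g\in G$ is the value of a unique normal word $\sigma(g)$;
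\item[(N2)] for all $g,h\in G$ there are factorizations without cancellation
$$\sigma(g)=p\alpha s,\qquad \sigma(h)=s^{-1}\beta q,\qquad \sigma(gh)=p\gamma q$$
with $|\alpha|,|\beta|,|\gamma|\leq\delta$.
\end{itemize}
\end{definition}

A normal form on $G$ extends to $G*F(X)$ with the same constant: a reduced word over $\Sigma\cup X^{\pm1}$ is normal if its subwords over $\Sigma$ are.

\begin{lemma}\label{Local}
A reduced word is normal as soon as its subwords of length at most $\delta+1$ are.
\end{lemma}
\begin{proof}
By induction the word is $wt$, with $w$ normal and $t$ a letter. In (N2) for this pair $s$ is empty. The normal words $\alpha\beta q$ and $\gamma q$ have the same value, so $wt=p\gamma q$.
\end{proof}

We need a relative form of Grushko's theorem, which goes back to Scott \cite{Sco73}.

\begin{fact}\label{Scott}
Let $Q=B_0*\dots*B_{m'}*F_{d'}$, with the $B_j$ non trivial. Suppose $Q$ is generated by $d$ elements together with non trivial finitely generated subgroups $A_0,\dots,A_m$, each conjugate into some $B_j$. Then $(m'+d',d')\leq(m+d,d)$ lexicographically. If equality holds, then $Q$ is the free product of the $A_i$ and the free group on the $d$ elements, and up to order the $A_i$ are conjugates of the $B_j$.
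\end{fact}
\begin{proof}
Factor the map $A_0*\dots*A_m*F_d\to Q$ into folds of graphs of groups with trivial edge groups (see \cite{KWM05}). Consider the pair $(v+b,b)$, where $v$ counts the non trivial vertex groups and $b$ is the first Betti number of the graph. A fold that kills a loop, or merges two non trivial vertex groups, lowers this pair. Any other fold changes neither the group nor its elliptic subgroups.
\end{proof}

The next fact combines the theorem on generalized products \cite{FV59} with the decidability of the monadic theory of $(\omega,<)$ \cite{Buc62}.

\begin{fact}\label{Buchi}
Let $\mathfrak N$ be the structure with a sort $(\omega,<)$ of levels, a sort for all functions $\omega\to\omega$, and a relation $\theta(f_1(i),\dots,f_k(i))$ for every formula $\theta$ of Presburger arithmetic. The theory of $\mathfrak N$ is decidable.
\end{fact}

\section{Trading words for basis elements}\label{Trade}

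In this section we work in an $\aleph_1$-saturated model of second order arithmetic, viewed as a two-sorted first order theory. Groups, words, graphs, homomorphisms, generation and free products are those of the model. Thus the length of a word may be a non standard number. The words \emph{finite}, \emph{infinite} and \emph{formula} keep their external meaning.

Fix a group $G$ with a normal form whose constant $\delta$ is finite, and disjoint rich sets $X,Y$. Put $H=G*F(X)$ and $\hH=H*F(Y)$. The symbols $\Sigma,W,\pi,\sigma$ refer to $H$, and a word has the colour of its value. For tuples in $\hH$ we write $u\equiv v$ if an automorphism of $\hH$ takes $u$ to $v$.

Let $\cA_N$ be the set of products of $N$ normal words, and let $\cA$ be the union of the $\cA_N$ for finite $N$. The reduced form of an element of $\cA_N$ is a concatenation of at most $N$ normal words. A subgroup of $W$ is \emph{tame} if it is generated by finitely many elements of $\cA$. The tame groups are directed by inclusion.

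Let $\Gamma_Q$ be the Stallings graph \cite{Sta83} of a tame group $Q$, that is, the union of the reduced loops at the base vertex of its Schreier graph. A letter $s=s^{-1}$ may label an edge that is its own reverse, which we call a half-loop. The \emph{nodes} of $\Gamma_Q$ are the base vertex, the vertices of degree at least $3$, and the vertices with a half-loop. They cut $\Gamma_Q$ into \emph{arcs}.

Since $Q$ is a free product of finitely many cyclic groups, there are finitely many arcs. Each is crossed by a generator, so its label lies in $\cA$, and is normal if the generators are normal. An arc is \emph{short} if its length is finite and \emph{long} otherwise. A \emph{cluster} is a component of the union of the nodes and the short arcs. For $Q\leq Q'$, the map $\Gamma_Q\to\Gamma_{Q'}$ takes nodes to nodes and clusters into clusters.

For $c\in W$ let $Q(c)$ be the smallest subgroup containing all $cuc^{-1}\in Q$ with $u$ a finite word. It is the fundamental group of a cluster if the vertex $Qc$ is at finite distance from one, and is trivial otherwise.

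Now mark an oriented edge in the middle of each long arc $e$, and choose distinct letters $y_e\in Y$ of colour $1$. Evaluate a path by applying $\pi$ to its labels, inserting $y_e$ after the marked edge of $e$. This defines a homomorphism
$$\Phi_Q:Q\to\hH,$$
and the choices matter only up to an automorphism of $\hH$ over $H$. Three properties are immediate.
\begin{itemize}
\item[($\Phi$1)] Killing $Y$ turns $\Phi_Q$ into $\pi$.
\item[($\Phi$2)] On every loop of finite length, at any vertex of the Schreier graph, $\Phi_Q$ agrees with $\pi$.
\item[($\Phi$3)] If $Q\leq Q'$, then $\Phi_{Q'}|_Q=\theta\Phi_Q$ for an endomorphism $\theta$ of $\hH$ fixing $H$.
\end{itemize}

Our aim is the following theorem.

\begin{theorem}\label{Locality}
Let $\phi$ be a formula and $a$ a tuple in $H$. For all large enough tame $Q$,
$$H\models\phi(a)\iff\hH\models\phi(\Phi_Q(\sigma a)).$$
\end{theorem}

The first lemma will take care of atomic formulas.

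\begin{lemma}\label{Normalize}
For tame $L$ and finite $N$ there is a tame $L^\sharp\geq L$ such that for every $k\in L\cap\cA_N$ we have $\sigma\pi(k)\in L^\sharp$, and $\Phi_Q(\sigma\pi(k))=\Phi_Q(k)$ for all tame $Q\geq L^\sharp$.
\end{lemma}
\begin{proof}
We use induction on $N$, the case $N=1$ being trivial. As the arcs have labels in $\cA$, only finitely many reduced paths $\omega$ of length at most $2\delta$ in $\Gamma_L$ are not normal. Attach to each a parallel path with the finite label $\sigma\pi(\omega)$, and fold. This gives a tame group $L^+$.

Write $k=w_1\cdots w_N$ as a concatenation of normal words. By (N2), $w_1w_2=p\alpha\beta q$ and $\sigma\pi(w_1w_2)=p\gamma q$, where $\gamma=\sigma\pi(\alpha\beta)$. So $k'=p\gamma qw_3\cdots w_N$ lies in $L^+\cap\cA_{N-1}$. It differs from $k$ by a finite loop of value $1$, so $\Phi_Q(k')=\Phi_Q(k)$ for $Q\geq L^+$. Apply the induction hypothesis to $L^+$.
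\end{proof}

\begin{definition}
A \emph{splitting} of a tame group $Q$ over a tame group $P$ is a decomposition
$$Q=P*Q(c_1)*\dots*Q(c_m)*F(e_1,\dots,e_d)$$
such that $c_j,e_i\in\cA$, $Q(c_j)\neq1$, $Q(1)\leq P$, and every non trivial $Q(c)$ is conjugate in $Q$ into $P$ or to some $Q(c_j)$.
\end{definition}

\begin{lemma}\label{Intrinsic}
Given such a splitting, let $z_1,\dots,z_{m+d}\in Y$ be distinct letters not used by $\Phi_P$, with the colours of $c_1,\dots,c_m,e_1,\dots,e_d$. There is an automorphism $\alpha$ of $\hH$ over $H$ such that $\alpha\Phi_Q=\Phi_P$ on $P$, and
$$\alpha\Phi_Q(c_juc_j^{-1})=z_j\pi(u)z_j^{-1}\ \text{ on }Q(c_j),\qquad \alpha\Phi_Q(e_i)=z_{m+i}.$$
\end{lemma}
\begin{proof}
Choose one $c$ for each $Q$-conjugacy class of non trivial groups $Q(c)$, other than that of $Q(1)$. Take letters $w_c$ with the colour of $c$. Let $U(Q)$ be the quotient of $H*Q*F(w_c)$ by the relations
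$$u=\pi(u)\ \text{ on }Q(1),\qquad cuc^{-1}=w_c\pi(u)w_c^{-1}\ \text{ on }Q(c).$$
Any other representative has the form $qcv$ with $q\in Q$ and $v$ finite, and is accounted for by the substitution $w_{qcv}=qw_c\pi(v)$. So $U(Q)$, with its maps from $H$ and $Q$, depends only on $Q$.

Take a maximal tree of $\Gamma_Q$ that restricts to a maximal tree of each cluster. List the tree paths to the clusters other than the base one, in order of distance, and then the loops through the long arcs outside the tree. The $\Phi_Q$-value of each contains exactly once a letter $y_e$ absent from the earlier ones. So these values form a basis of $H*F(y_e)$ over $H$. Hence $\Phi_Q$ extends to an embedding of $U(Q)$ in $\hH$, over $H$, as a free factor whose complement is free on a rich set.

Free factors are malnormal. So the non trivial $P(c)$ are exactly the non trivial $Q(c)$ contained in $P$, and two of them are conjugate in $Q$ only if they are conjugate in $P$. Therefore $U(Q)=U(P)*F(w_{c_j},e_i)$. The formulas in the statement thus define a second embedding of the same kind, and any two such embeddings differ by an automorphism over $H$.
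\end{proof}

The next lemma says that finitely many identifications account for all long repetitions. Suppose that $K$ contains words $u_1,\dots,u_m$, called \emph{tiles}. A path in $\Gamma_K$ is \emph{tiled} if it is a subpath of a concatenation of the loops $u_i^{\pm1}$.

\begin{lemma}\label{Sync}
Let $u_1,\dots,u_m$ be finitely many reduced words, and let $\lambda>0$ satisfy $|u_i|\leq n\lambda$ for some finite $n$. There is a finite set $S$ of subwords of the $u_i^{\pm1}$, containing the $u_i$, with the following property. For all tame $K\supseteq S$, any two tiled paths in $\Gamma_K$ with the same reduced label of length at least $\lambda$ coincide.
\end{lemma}
\begin{proof}
We use induction on $m$. Let $\ell=\max|u_i|$. If $\ell$ is finite, put all letters of the tiles in $S$. Otherwise call $u_i$ \emph{big} if $\ell/|u_i|$ is finite, and \emph{tiny} if not. Decreasing $\lambda$, we may assume that it is an integer at most the length of every big tile. Put in $S$ the set given by induction for the tiny tiles and $\lambda/40$. Cut the big tiles into finitely many blocks, of lengths between $\lambda/40$ and $\lambda/20$, and put the blocks in $S$.

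Call a path \emph{simple} if it lies within one big tile or is tiled by tiny tiles. We arrange that every simple occurrence of a block or inverse block $s$ starts at the base vertex. The occurrences tiled by tiny tiles all coincide, so for these it is enough to add one prefix of a tiny tile or of its inverse.

For the others, divide each big $u_i^{\pm1}$ into finitely many intervals of length at most $|s|/2$. For each interval, add the prefix that ends where the first occurrence of $s$ in that interval starts. The distance from there to any later start in the interval is a period of $s$. By the theorem of Fine and Wilf \cite{FW65} it is a multiple of the least period $p$. So it is enough to add the prefix of $s$ of length $p$.

A tiled path of length $\lambda$ consists of at most three simple paths. So two such paths with the same label have corresponding simple subpaths of length at least $\lambda/5$. If both are tiled by tiny tiles, they coincide. Otherwise one of them contains a block, and both occurrences of that block start at the base vertex. As $\Gamma_K$ is folded, the two paths coincide.
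\end{proof}

\begin{definition}
A \emph{closed chain} $\cK$ is an increasing sequence $(K_j)_{j<\omega}$ of non trivial groups, each generated by finitely many normal words, such that the following hold for every $K\in\cK$.
\begin{itemize}
\item[(C1)] For some $K'\in\cK$, the map $\Gamma_K\to\Gamma_{K'}$ sends all nodes, and all neighbours of the base vertex, to the base vertex.
\item[(C2)] Let $\Delta$ be a union of arcs of $\Gamma_K$. Suppose their labels are concatenations of finitely many different words of length at most $\ell$, where $\ell$ is infinite. For each finite $n$ there is $K'\in\cK$ such that any two reduced paths in $\Delta$ with the same label of length at least $\ell/n$ have the same image in $\Gamma_{K'}$.
\end{itemize}
\end{definition}

\begin{lemma}\label{Chain}
Every finite set of normal words lies in a member of a closed chain.
\end{lemma}
\begin{proof}
Condition (C1) is met by adding finitely many letters and prefixes of generators. For (C2), fix $K$, $\Delta$, $n$ and the number $m$ of tiles. If $m$ tiles suffice at all, let $\ell_0$ be least such that $m$ tiles of length at most $\ell_0$ suffice. These may be taken to be subwords of arcs, hence normal. Add the words for (C1), and the set $S$ of Lemma \ref{Sync} for $\lambda=\ell_0/n$. Every path in $\Delta$ then maps to a tiled path. So each $K$ raises countably many requirements, each met by adding finitely many normal words, and we meet them all in $\omega$ steps.
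\end{proof}

Fix a closed chain $\cK$. Let $\cP$ be the family of groups $\langle K,R\rangle$, where $K\in\cK$ and $R$ is a finite set of letters that are not elements of $\bigcup\cK$. By (C1), the graph of $\langle K,R\rangle$ is $\Gamma_K$ with one loop or half-loop attached at the base for each letter of $R$. So its arcs are normal. The family $\cP$ is directed, and every letter lies in one of its members.

The following lemma is the heart of the argument.

\begin{lemma}\label{Triangular}
Let $P_0\in\cP$, let $Q\geq P_0$ be tame, and let $y\in Q$ be normal. Then $Q$ has a splitting over a group $P$ with $P_0\leq P\leq P_1$ for some $P_1\in\cP$. It can be chosen so that $y=g_1\cdots g_t$, where each $g_k$ lies in $P$, lies in some $Q(c_j)$, or is some $e_i^{\pm1}$, and all partial products $g_1\cdots g_k$ lie in $\cA_N$ for one finite $N$.
\end{lemma}
\begin{proof}
All paths in this proof run between nodes. Call a path in $\Gamma_Q$ \emph{known} if it is normal and its label lies in $\bigcup\cK$.

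\medskip\noindent\textit{Claim.} Let $U$ consist of the nodes and some arcs of $\Gamma_Q$, and let $\cD$ be a finite set of known paths in $U$. The groupoid of paths in $U$ has a basis, consisting of the short arcs of $U$, some long arcs and some known paths, such that:
\begin{itemize}
\item[(a)] each path of $\cD$ is a product of short arcs and known basis elements;
\item[(b)] for some finite $N$, every normal path in $U$ is a product of basis elements and their inverses, with all partial products labelled in $\cA_N$.
\end{itemize}

\noindent\textit{Proof.} We use induction on the number of long arcs. If there are none, take the arcs themselves. Otherwise let $e$ be a longest arc of $U$. If no path of $\cD$ crosses $e$, put $e$ in the basis and pass to $U\setminus e$.

Suppose that some path of $\cD$ crosses $e$. Read the labels of $\cD$ as loops in some $\Gamma_K$ with $K\in\cK$, and let $\Delta$ be the union of the arcs they cross. Each arc of $\Delta$ can be read in $U$, so it is a concatenation of arcs of $U$ and of two partial arcs. By (C2) there is $K'\in\cK$ such that all crossings of $e$ in a given direction correspond to a single path in $\Gamma_{K'}$.

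Map the paths of $\cD$ to the fibre product of $U$ and $\Gamma_{K'}$. Cut their union at their endpoints, at the vertices of degree at least $3$, and at the vertices with a half-loop. These vertices project to nodes in both factors, so we obtain finitely many pieces. The pieces project to a set $\cD'$ of subpaths of the paths of $\cD$. They are known, by (C1), and they generate the paths of $\cD$.

The arc $e$ has just one lift in the union. So exactly one member of $\cD'$ crosses $e$, and it does so once. Write it as $c=\alpha e\beta$. Put $c$ in the basis in place of $e$, and apply the induction hypothesis to $U\setminus e$ and $\cD'\setminus\{c\}$. For (b), replace each $e$ in a normal path by $\alpha^{-1}c\beta^{-1}$, and rewrite the normal paths $\alpha^{-1}$, $\beta^{-1}$ and those between occurrences of $e^{\pm1}$. This raises $N$ by at most $2$, and proves the claim.

\medskip
Write $P_0=\langle K,R\rangle$, and apply the claim to $\Gamma_Q$ and the normal generators of $K$. Let $\Theta$ be the graph whose edges are the basis elements. The short arcs and the known basis elements form a subgraph. Let $\Theta_0$ be its component at the base vertex, and let $P$ be the fundamental group of $\Theta_0$. Then $P_0\leq P$ by (a), and the edge labels of $\Theta_0$ lie in some $P_1\in\cP$.

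Each cluster lies in $\Theta_0$ or is disjoint from it. A maximal tree of $\Theta$ that restricts to maximal trees of $\Theta_0$ and of the other clusters gives the splitting. Finally write $y$ as in (b), and close up each edge with tree paths. These finitely many tree paths have labels in $\cA$.
\end{proof}

A \emph{frame} for a tame group $L$ consists of a group $P\in\cP$, non trivial groups $R_j=c_jS_jc_j^{-1}$ for $1\leq j\leq m$, and elements $e_1,\dots,e_d$, such that $L\leq\langle P,R_j,e_i\rangle$. Here $c_j,e_i\in\cA$, and each $S_j$ is generated by finitely many finite words. A frame is \emph{minimal} if $(m+d,d)$ is lexicographically least. It stays minimal when $P$ is enlarged in $\cP$.

\begin{lemma}\label{Frame}
Let $Q$ be the group generated by a minimal frame.
\begin{itemize}
\item[(i)] $Q=P*R_1*\dots*R_m*F(e_1,\dots,e_d)$ is a splitting over $P$, with $R_j=Q(c_j)$.
\item[(ii)] If $n\in Q$ is normal and $\Phi_Q(n)\in\Phi_Q(P)$, then $n\in P$.
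\end{itemize}
\end{lemma}
\begin{proof}
(i) Apply Lemma \ref{Triangular} to $P\leq Q$. The resulting splitting yields another frame, and each $R_j\leq Q(c_j)$ is conjugate into one of its factors. By minimality we are in the case of equality in Fact \ref{Scott}.

(ii) Suppose $Pc$ is a node of $\Gamma_P$. By (C1) we can enlarge $P$ to $P'\in\cP$ with $c\in P'$. Let $Q'=\langle P',Q\rangle$. By (i), $Q(c)\leq Q'(c)=cQ'(1)c^{-1}\leq P'$ and $Q\cap P'=P$. So $Q(c)\leq P$. This gives the following.
\begin{itemize}
\item[$(*)$] Let $\omega$ be a path in $\Gamma_P$ that meets a node and maps into a cluster of $\Gamma_Q$. Any path in that cluster with the same ends as the image of $\omega$ lifts to the Schreier graph of $P$ with the same ends as $\omega$.
\end{itemize}
On the other hand, a reduced path in $\Gamma_P$ that meets no node is normal.

Choose a shortest $p\in P$ with $\Phi_Q(p)=\Phi_Q(n)$. Cut the loops $p$ and $n$ in $\Gamma_Q$ into long arcs and paths in clusters. Two letters of $Y$ can cancel in their values only at a subpath $e\omega e^{-1}$, where $\omega$ is a non empty loop in a cluster and $\pi(\omega)=1$. Such an $\omega$ is not normal, so it does not occur in $n$. If it occurred in $p$, it would be closed in $\Gamma_P$ by $(*)$, and deleting it would shorten $p$.

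So $p$ and $n$ cross the same long arcs in the same order, and corresponding paths in clusters have the same ends and the same values. Each such path in $p$ is either normal, and then equal to the one in $n$, or is covered by $(*)$. Hence $n$ lifts to a loop at the base of $\Gamma_P$.
\end{proof}

We can now move an arbitrary normal word into a member of $\cP$.

\begin{proposition}\label{Detach}
Let $k$ be a tuple in a member of $\cP$, let $y$ be a normal word, and let $L$ be tame. There is a normal word $y^\flat$ in a member of $\cP$ with the following property. For every large enough $P\in\cP$ there is a tame $Q\geq\langle L,k,y\rangle$ such that $\Phi_Q(k,y)\equiv\Phi_P(k,y^\flat)$.
\end{proposition}
\begin{proof}
We may assume that $L$ contains $k$ and $y$. Apply Lemma \ref{Triangular} to $y$ and the group generated by a minimal frame for $L$. By Fact \ref{Scott} we get another minimal frame $(P_1,R_j,e_i)$, together with an expression $y=g_1\cdots g_t$ as in that lemma. Enlarge $P_1$ so that it contains $k$ and the groups $S_j$.

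Let $z_1,\dots,z_{m+d}$ be new symbols with the colours of the $c_j$ and $e_i$. By Lemma \ref{Frame}(i) there is a homomorphism $f$ from $\langle P_1,R_j,e_i\rangle$ to $P_1*F(z)$ which fixes $P_1$ and satisfies
$$f(c_juc_j^{-1})=z_juz_j^{-1}\ \ (u\in S_j),\qquad f(e_i)=z_{m+i}.$$
Let $\rho$ be the homomorphism from $P_1*F(z)$ to $L_1=\langle P_1,c_j,e_i\rangle$ which fixes $P_1$ and sends $z_j$ to $c_j$ and $z_{m+i}$ to $e_i$.

Regard $f(y)=f(g_1)\cdots f(g_t)$ as a product of elements of $P_1$ and symbols $z^{\pm1}$. Under $\rho$, each partial product becomes some $g_1\cdots g_l$ or $g_1\cdots g_lc_j$. So $\rho$ maps every segment of this product into $\cA_N$, for one finite $N$. Take $L_1^\sharp$ for this $N$, as in Lemma \ref{Normalize}. Let $Q_2$ be generated by a minimal frame for $L_1^\sharp$ whose first component $P_2$ contains $P_1$.

Extend $\Phi_{Q_2}$ by the identity on $F(z)$, and cancel symbols until $\Phi_{Q_2}(f(y))$ has a reduced form $h_0z^{\pm1}h_1z^{\pm1}\cdots$ in $\hH*F(z)$. Each $h_i\in\hH$ is the image of a segment $w_i$ of our product. Since $h_i$ does not involve the symbols $z$, we may substitute anything for them. Substituting $1$ gives $h_i\in\Phi_{Q_2}(P_1)$. Substituting $\Phi_{Q_2}(\rho z)$ gives $h_i=\Phi_{Q_2}(\rho w_i)$.

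Put $n_i=\sigma\pi(\rho w_i)$. By Lemma \ref{Normalize}, $n_i\in Q_2$ and $\Phi_{Q_2}(n_i)=h_i$. By Lemma \ref{Frame}(ii), $n_i\in P_2$. Let $y^\flat=n_0z^{\pm1}n_1z^{\pm1}\cdots$. It has the same image as $f(y)$ under $\Phi_{Q_2}$. By Lemma \ref{Intrinsic} the same is true under $\Phi_{P_2}$, and by ($\Phi$3) under $\Phi_{P'}$ for all $P'\geq P_2$ in $\cP$.

By saturation we can identify the symbols $z$ with a set $Z$ of letters of $X$, of the right colours, that occur neither in $\Gamma_{P_2}$ nor in any $\Gamma_K$ with $K\in\cK$. Then $y^\flat$ is a normal word in $\langle P_2,Z\rangle$. Every large $P\in\cP$ has the form $\langle P',Z\rangle$, where $P'\geq P_2$ does not involve $Z$. Put $Q=\langle P',R_j,e_i\rangle$. By Lemmas \ref{Frame}(i) and \ref{Intrinsic}, $\Phi_Q(k,y)\equiv\Phi_{P'}(k,f(y))$, with the symbols $z$ read as letters of $Y$. Exchanging these letters with $Z$ gives $\Phi_P(k,y^\flat)$.
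\end{proof}

\begin{proof}[Proof of Theorem \ref{Locality}]
We use induction on the formula. For a term $w$, Lemma \ref{Normalize} gives $w(\Phi_Q(\sigma a))=\Phi_Q(\sigma(w(a)))$ for large $Q$. By ($\Phi$1) this element has the colour of $w(a)$, and is trivial exactly when $w(a)$ is. Boolean connectives are clear.

Let $\psi(x)$ be $\exists y\,\phi(x,y)$. If $H\models\psi(a)$, the induction hypothesis applied to a witness shows that $\psi(\Phi_Q(\sigma a))$ holds for all large $Q$. It remains to assume that $\psi(\Phi_Q(\sigma a))$ holds for arbitrarily large $Q$, and to prove $\psi(a)$.

Choose a closed chain $\cK$ with $\sigma a$ in $K_0$. For each $j$ choose $Q_j\geq K_j$ such that $\psi(\Phi_{Q_j}(\sigma a))$ holds. Here the inserted letters may as well be unused letters of $X$. By saturation there is a group $C\leq W$, finitely generated in the sense of the model and containing every $K_j$, together with a set of marked edges of $\Gamma_C$, such that:
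\begin{itemize}
\item the marked edges are at infinite distance from the nodes and from each other;
\item if $\Psi:C\to W$ inserts after the marked edges distinct letters of $X$ that have colour $1$ and do not occur in $\Gamma_C$, then $H\models\psi(\pi\Psi(\sigma a))$.
\end{itemize}

For $K\in\cK$, the graph of $\Psi K$ arises from $\Gamma_K$ by inserting letters in long arcs, far from the nodes and from each other. It follows that $\Psi\cK$ is a closed chain. Indeed (C1) is clear. For (C2), delete the inserted letters from the tiles and from the two paths, and replace $n$ by $3n$.

Extend $\Psi$ to each $P=\langle K,R\rangle\in\cP$ by the identity on $R$. The groups $\Psi P$ form the family associated with $\Psi\cK$. We note two properties of the isomorphisms $\Psi:P\to\Psi P$.

First, $k\in P$ is normal if and only if $\Psi k$ is. One direction follows from (N1). For the other, a subword of $k$ of length at most $\delta+1$ is either a subword of $\Psi k$ or lies within an arc of $\Gamma_K$, so Lemma \ref{Local} applies. Second, $\Phi_{\Psi P}(\Psi k)\equiv\Phi_P(k)$ for every tuple $k$ in $P$, because an automorphism $y_e\mapsto h_ey_eh'_e$ with $h_e,h'_e\in H$ absorbs the inserted letters.

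Let $b=\pi\Psi(\sigma a)$, so that $\sigma b=\Psi(\sigma a)$, and choose $y$ with $H\models\phi(b,y)$. Apply the induction hypothesis to $(b,y)$, and then Proposition \ref{Detach} to the chain $\Psi\cK$. We get a normal word $y^\flat$ such that $\phi(\Phi_{\Psi P}(\sigma b,y^\flat))$ holds for all large $P\in\cP$. Then $y'=\Psi^{-1}(y^\flat)$ is normal, and $\phi(\Phi_P(\sigma a,y'))$ holds for all large $P\in\cP$.

Suppose that $\phi(a,\pi y')$ were false. Then $\lnot\phi(\Phi_Q(\sigma a,y'))$ would hold for all large tame $Q$, by induction. By Proposition \ref{Detach} for $\cK$, with $k=(\sigma a,y')$, it would hold for all large $P\in\cP$ as well, a contradiction.
\end{proof}

\section{The width of a shortest solution}\label{Width}

We return to ordinary countable groups. Our aim is to apply Theorem \ref{Locality} to normal forms whose letters are long blocks. These are best described by paths.

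\begin{definition}
A \emph{path system} for a group $G$ consists of a free $G$-set $V$, containing $G$ as an orbit, and a sequence $[u,v]$ of distinct vertices from $u$ to $v$ for each $u,v\in V$. We require that the assignment be equivariant, that $[v,u]$ be the reverse of $[u,v]$, and that every segment of a path be the path between its ends.

An \emph{edge} is a path with two vertices, and its \emph{label} is its orbit. The system has \emph{constant} $\delta$ if, for all $u,v,w$, at most $\delta$ edges of $[u,v]$ lie neither on $[u,w]$ nor on $[w,v]$.
\end{definition}

Two paths starting at the same vertex intersect in an initial segment. Moreover no edge lies on all three sides of a triangle. Indeed, if $a$ preceded $b$ on $[u,v]$ and both lay on the other two sides, then $[b,w]$ would contain $a$ as a segment of $[v,w]$, and would not as a segment of $[u,w]$. So a triangle consists of three shared legs and three middle parts with at most $\delta$ edges each.

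\begin{lemma}\label{Paths}
Given a path system with constant $\delta$, identify $V$ with $G\times(\{1\}\cup T)$, where $G=G\times\{1\}$, and give the elements of $T$ colour $1$. The labels of edges are the letters of a normal form with constant $\delta$ on $G*F(T)$. The edge from $(g,t)$ to $(g',t')$ has value $t^{-1}g^{-1}g't'$, and for $g\in G$ the word $\sigma(g)$ is the label of $[1,g]$.
\end{lemma}
\begin{proof}
Cut the reduced form of an element of $G*F(T)$ after each letter $t$ and before each letter $t^{-1}$. This writes it uniquely as a product of non trivial factors $t_i^{-1}g_it_i'$ with $t_i'\neq t_{i+1}$. Replace each factor by the label of the path from $(1,t_i)$ to $(g_i,t_i')$. Condition (N1) is clear. For (N2), cancel whole factors as long as possible. If the next two factors combine into one, use the description of triangles above.
\end{proof}

As a first application we remove the difference between a free product and its free product with a free group. Without colours this is due to Sela \cite{Sel10}, and for free groups it is the theorem of \cite{Sel06,KM06}.

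\begin{proposition}\label{Elementary}
Let $G=A*B$ be countable, with $|A|\geq2$, $|B|\geq3$ and $\chi(G)=D$. If $X$ is rich, then $G\prec G*F(X)$.
\end{proposition}
\begin{proof}
For every $M$ and all large $L$ there are $M$ reduced words of $2L$ syllables, starting in $A$ and ending in $B$, such that no word of $L$ syllables occurs twice in them and their inverses. To see this, fix the $A$-syllables and choose each $B$-syllable at random from two non trivial elements. There are $O(M^2L^2)$ pairs of positions, and each pair carries the same word with probability exponentially small in $L$.

Pass to an $\aleph_1$-saturated elementary extension of the standard model of second order arithmetic, and take such words, the \emph{markers}, with $M$ infinite. Cut each reduced form in the middle of every occurrence of a marker or its inverse. The cuts are more than $L$ apart, so this defines a path system on $V=G$ with constant $3$, and hence a normal form. Every standard element other than $1$ is a single letter.

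Let $x_1,\dots,x_m\in X$ be distinct, with $m$ finite. Divide the markers into $m$ infinite sets, and let $u_i$ be the product of the markers in the $i$th set. Then $\sigma(u_i)$ has infinitely many letters that occur just once, up to inversion, in the tuple $\sigma(u)$. For any tame $Q$ containing $\sigma(u)$, one of these letters lies on a long arc. That arc is crossed once by $\sigma(u_i)$ and not at all by the other $\sigma(u_j)$. So $\Phi_Q(\sigma u)$ is part of a basis of $\hH$ over $H$.

Choose standard $g_i\in G$ with $\chi(u_ig_i)=\chi(x_i)$. By Theorem \ref{Locality} and ($\Phi$2), the tuples $(u_ig_i)$ and $(x_i)$ satisfy the same formulas in $H=G*F(X)$ over the standard elements of $G$. So if a formula over these elements has a solution $w(x_1,\dots,x_m)$, it has the solution $w(u_1g_1,\dots,u_mg_m)$ in the extension of $G$. It therefore has a solution in $G$, and the Tarski--Vaught test applies.
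\end{proof}

From now on $H=A*B*F(X)$, with $A,B$ countable and $X$ rich. A \emph{syllable} is a non trivial element of $A$ or $B$, or a letter of $X^{\pm1}$. The \emph{length} of an element is its number of syllables. Prefixes of reduced forms give a path system on $V=H$ with constant $1$. We will coarsen it again and again. Some care is needed because of elements of order $2$.

An edge $\{v,w\}$ is \emph{inverted} if an element of $H$ exchanges its ends. To \emph{halve} it, add two vertices $v',w'$ and replace $v,w$ by $v,v',w',w$ in every path. The edge $\{v',w'\}$ is called a \emph{hinge}, and the edges on its two sides are the \emph{halves}. A path that starts or ends at $v'$ is obtained from the path that starts or ends at $v$ by adding the edge $\{v',v\}$ and removing any backtracking.

Halving all inverted edges other than hinges gives a path system in which only the hinges are inverted, and no two hinges are adjacent. The \emph{string} of a path is the sequence of labels of its edges other than hinges. No letter of a string is its own inverse.

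A \emph{gap} is the vertex or hinge between two consecutive letters $x,y$ of a string. Its \emph{type} is $(x,y)$, which we identify with $(y^{-1},x^{-1})$. It is a \emph{mirror} if $y=x^{-1}$.

\emph{Level} $0$ is obtained by halving the initial system. To pass from level $i$ to level $i+1$, delete from each path the vertices of certain gaps, so that the \emph{blocks} between the remaining gaps become edges, and then halve. The rule is as follows.
\begin{itemize}
\item For even $i$, choose a linear order on the types, in which the mirror types come first and the types $(x,x)$ come last. Keep a gap if and only if it has a neighbouring gap on each side and is strictly smaller than both.
\item For odd $i$, delete the mirrors.
\end{itemize}
A \emph{scheme} is a choice of all these orders.

\begin{lemma}\label{Thin}
For every scheme, every level is a path system with constant $100$.
\end{lemma}
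\begin{proof}
The rules are equivariant and symmetric. A segment between two surviving vertices has the same surviving gaps when considered on its own. For odd $i$ this is clear. For even $i$, the first and last gaps of the segment are deleted in both cases, since kept gaps are never adjacent, and the other gaps have unchanged neighbours. So each level is a path system.

Let $b$ bound the number of letters on one side of a triangle that are shared with neither other side. At level $0$ we can take $b=6$. The fate of a gap depends on two letters on each side of it. So the gaps that separate unshared blocks lie among $b+3$ consecutive gaps.

For odd $i$, halving a block gives no more letters than the block contained. So the unshared blocks give at most $b+6$ letters. Afterwards the only mirrors are the new hinges, and possibly the first and last gaps of a path with a new endpoint. The same is true at level $0$.

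For even $i$, there are at most $b/2+3$ unshared blocks. By the last remark, every mirror is kept unless it is one of the first two or last two gaps. The middle gap of an inverted block is a mirror, so only the first and last blocks can be halved.

In both cases, moving the corners of the triangle to new vertices costs at most $4$ more letters. So $b$ is replaced alternately by at most $b/2+10$ and $b+10$, and never exceeds $40$. With the hinges there are at most $81$ edges.
\end{proof}

For $g\in H$ let $g^{(i)}$ be the string of $[1,g]$ at level $i$. Thus $g^{(0)}$ is the reduced form of $g$, with each syllable $\iota$ of order $2$ written as two halves $\iota^+\iota^-$. On these paths, every vertex outside $H$ is adjacent to its hinge. So the label of a block is determined by its string, and the block is inverted exactly when its string is its own inverse.

The \emph{expansion} of a letter at level $i+1$ is the string of its block, or the first or second half of that string if the letter is a half. Expansion commutes with inversion and takes $g^{(i+1)}$ to $g^{(i)}$. Even steps shorten every string of length greater than $2$, and odd steps lengthen none. So $|g^{(i)}|\leq2$ for large $i$.

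\begin{definition}
The \emph{width} of a tuple $a$ in $H$, for a given scheme, is the supremum over $i$ of the number of different letters in the strings $a_j^{(i)}$ and their inverses.
\end{definition}

\begin{lemma}\label{Shape}
If a tuple has width at most $r$, then the expansion of each of its letters has the form $uz^nv$, with $|z|\leq2$ and $|u|,|v|\leq r^2$.
\end{lemma}
\begin{proof}
For odd $i$, a block alternates between $x$ and $x^{-1}$. Let $i$ be even. Adjacent gaps have the same type only inside a power of a letter, and there they exceed their other neighbours. A block contains no gap that is strictly smaller than two neighbours. So its gaps increase strictly, stay constant along a power, and then decrease strictly. There are at most $r^2$ types.
\end{proof}

We come to the main result of this section.

\begin{proposition}\label{Short}
Given a formula $\phi(x,y)$ and a number $w$, one can compute $r$ such that the following holds for all countable $A,B$ and all schemes. If the tuple $a$ has width at most $w$, then every shortest element $y$ with $H\models\phi(a,y)$ has width at most $r$.
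\end{proposition}
\begin{proof}
It is enough to show that for some $r$ the statement is provable in second order arithmetic. It is then true, and $r$ is found by enumerating proofs. Suppose not. By compactness there is an $\aleph_1$-saturated model containing $A,B,a,y$, a scheme and a level $i$, such that $a$ has width at most $w$, $y$ is a shortest solution, and $y^{(i)}$ has infinitely many different letters.

By Lemmas \ref{Thin} and \ref{Paths}, level $i$ gives a normal form with constant $100$ on $H*F(T)$. We choose the identification $V=H\times(\{1\}\cup T)$ so that each added vertex $v'$ has the same $H$-coordinate as $v$. Along $[1,y]$ the $H$-coordinates then run in order through prefixes of the reduced form of $y$, and they change at least once in any three consecutive edges.

Put $H_1=H*F(T)*F(X')$ with $X'$ rich, so that $H\prec H_1\prec\hH_1$. Apply Theorem \ref{Locality} to $H_1$ and $(a,y)$. Only finitely many letters occur in $\sigma a$, since each hinge is determined by the adjacent letter. We take $Q$ to contain all of them. Then $\Phi_Q(\sigma a)=a$, so $\hH_1\models\phi(a,\Phi_Q(\sigma y))$.

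The short arcs carry finitely many letters, so $\sigma y$ crosses at least one long arc. Each long arc $e$ that it crosses has the label of a path from a vertex $(g,t)$ to a vertex $(g',t')$. An automorphism of $\hH_1$ over $H_1$ takes the $\Phi_Q$-value of each such $e$ to $t^{-1}z_et'$, where the $z_e\in Y$ are distinct letters of suitable colours.

In the image of $\Phi_Q(\sigma y)$ all letters of $T$ cancel. What remains is the reduced form of $y$, with some subwords of infinite length replaced by single letters $z_e^{\pm1}$. Renaming the $z_e$ as unused letters of $X$ gives a shorter solution in $H$, a contradiction.
\end{proof}

\section{Decidability}\label{Codes}

We finally show that tuples of bounded width can be handled inside the structure $\mathfrak N$ of Fact \ref{Buchi}. Let $\mathfrak M$ be the disjoint union of $\mathfrak N$, the coloured groups $A$ and $B$, and the coloured set $X$.

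Suppose that a tuple $a$ has width at most $r$ for some scheme. An \emph{$r$-code} for $a$ consists of the following data.
\begin{itemize}
\item[(1)] For each $i$, a list without repetitions of the letters in the strings $a_j^{(i)}$ and their inverses, with the action of inversion. Letters are referred to by their positions in the list. A letter at level $0$ is given by an element of $A$, $B$ or $X$ and a tag.
\item[(2)] For each letter at level $i+1$, its expansion $uz^nv$ as in Lemma \ref{Shape}, and whether it is a whole block, a first half or a second half.
\item[(3)] For each even $i$, the order on the types formed from the listed letters.
\item[(4)] For all $i$ from some point on, the strings $a_j^{(i)}$, which have length at most $2$.
\end{itemize}
Apart from the syllables at level $0$ and the exponents $n$, the data at each level range over a finite set that depends only on $r$ and the length of the tuple. So a code is a finite tuple from $\mathfrak M$.

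\begin{lemma}\label{Definable}
The set of $r$-codes, for all schemes together, is definable in $\mathfrak M$. So are the conditions $\chi(a_j)=d$ and $a_1a_2=a_3$ on the coded tuple. The defining formulas can be computed, and do not depend on $A$ and $B$.
\end{lemma}
\begin{proof}
The expansion of a string of bounded length is a product of boundedly many powers of bounded words. Its letter in a given position is therefore a Presburger-definable function of that position and the exponents. So equalities between subwords of such expansions, and their inverses, are Presburger-definable. We will freely quantify over further bounded data at each level.

To recognize a code, consider the strings obtained by expanding the recorded ones. We first require that each recorded string expand to the one recorded below it. Let $F_i$ be the set of subwords of length at most $4$ of the $j$th string at level $i$, with its ends marked. At large levels $F_i$ can be read off from (4). In general it is determined by $F_{i+1}$ and the expansions. So the sequence $(F_i)$ is definable.

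Now we require that the lists have no repetitions, consist of the letters that occur and their inverses, and carry the correct inversion and admissible orders. We require that the strings at level $0$ come from reduced forms, which is a condition on $F_0$. Lastly, we require that the string at level $i+1$ arise from the one at level $i$ by the given rule. This means that the right gaps are kept, and that exactly the self-inverse blocks appear as pairs of halves. As the fate of a gap depends on two letters on each side, this is a definable condition on $F_{i+1}$ and the expansions. If all this holds, we can extend the orders level by level to a scheme for which the data are a code.

For the colours, give $\iota^+$ the colour of $\iota$ and $\iota^-$ the colour $1$. The colours of the listed letters are then computed from each level to the next, using only the exponents modulo $|D|$.

Suppose that $a_1a_2=a_3$. By Lemma \ref{Thin},
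$$a_1^{(i)}=p_i\alpha_is_i,\qquad a_2^{(i)}=s_i^{-1}\beta_iq_i,\qquad a_3^{(i)}=p_i\gamma_iq_i,$$
where $p_i,s_i,q_i$ are the strings of the three shared legs, and $|\alpha_i|,|\beta_i|,|\gamma_i|\leq100$. The legs are the longest common prefixes of the corresponding strings, so the expansion of a leg at level $i+1$ is part of the leg at level $i$. Hence there are strings $p,s,q$ such that $\alpha_{i+1},\beta_{i+1},\gamma_{i+1}$ expand to
\begin{equation}\label{Step}
p\alpha_is,\qquad s^{-1}\beta_iq,\qquad p\gamma_iq.
\end{equation}
At level $0$, the string $p_0$ does not end with a letter $\iota^+$. Moreover $\alpha_0,\beta_0,\gamma_0$ are either all empty, or are three syllables of one factor with $\alpha_0\beta_0=\gamma_0$.

Conversely, suppose we have bounded strings $\alpha_i,\beta_i,\gamma_i$ that fit the recorded strings in this way at some large level, satisfy \eqref{Step} below that level, and satisfy the conditions at level $0$. Expanding shows that $a_1a_2=a_3$. The existence of such strings is definable, since we can carry the last letter of $p_i$ along with them.
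\end{proof}

\begin{proposition}\label{Translate}
Given a formula $\phi(x)$ and a number $w$, one can compute a formula $\phi^w$, independent of $A$ and $B$, such that for every $w$-code $c$ of a tuple $a$,
$$H\models\phi(a)\iff\mathfrak M\models\phi^w(c).$$
\end{proposition}
\begin{proof}
We may assume that the atomic subformulas have the form $\chi(x)=d$ or $x_1x_2=x_3$. These are covered by Lemma \ref{Definable}, and Boolean connectives are clear.

For $\exists y\,\phi(x,y)$, compute $r$ as in Proposition \ref{Short}. Say that a code $c'$ for a tuple with one more entry \emph{extends} $c$ if the lists of $c$ are initial segments of those of $c'$, the data (1)--(3) of $c$ reappear in $c'$, and the data (4) of $c$ reappear at all large levels. This relation is definable. Our formula says that some $(w+r)$-code $c'$ extends $c$ and satisfies $\phi^{w+r}(c')$.

Such a $c'$ codes a tuple $(a,y)$, and $H\models\phi(a,y)$ by induction. Conversely, suppose that $\phi(a,y)$ has a solution, and fix a scheme for which $c$ is a code. A shortest solution $y$ has width at most $r$ for this scheme. So $(a,y)$ has a $(w+r)$-code that extends $c$.
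\end{proof}

\begin{proof}[Proof of Theorem \ref{Main}]
By the L\"owenheim--Skolem theorem, applied to $A*B$ with predicates for the factors and a large enough fragment of set theory, it is enough to treat countable $A$ and $B$.

Sentences about the factors tell us whether one of them is trivial or both have order $2$. In the first case there is nothing to prove. In the second, each colouring of the infinite dihedral group is interpretable in Presburger arithmetic. Sentences about the factors also determine $\chi(A*B)$, so we may assume that it is $D$. Then $A*B\prec H$ by Proposition \ref{Elementary}.

A tuple $(\bar a,\bar b)$ of $k$ elements of the factors has width at most $2k$ for every scheme, and its codes are definable from it in $\mathfrak M$. By Proposition \ref{Translate} we can compute a formula that holds of $(\bar a,\bar b)$ in $\mathfrak M$ exactly when $A*B\models\phi(\bar a,\bar b)$. A formula about a disjoint union is effectively equivalent to a Boolean combination of formulas about its parts \cite{FV59}. The sentences about $\mathfrak N$ can be decided by Fact \ref{Buchi}, and those about the coloured set $X$ can be decided directly. What is left is $\phi^*$.
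\end{proof}

\begin{proof}[Proof of Corollary \ref{Dec}]
Part (i) follows by induction on the number of factors, and the same argument applies to coloured groups. For (ii), choose $\chi$ with kernel contained in all the given subgroups, which are then unions of colour classes. A finite coloured group is decidable, and a coloured copy of $\Z$ is definable in Presburger arithmetic.

For (iii), let $p,q\geq2$ be coprime, and let $\chi:\Z/p*\Z/q\to\Z/pq$ send the two generators to $q$ and $p$. The torus knot group $\langle x,y\mid x^p=y^q\rangle$ has centre $\langle x^p\rangle$. Its abelianization map, $x\mapsto q$, $y\mapsto p$, is injective on the centre. So the group is isomorphic to
$$\{(g,n)\in(\Z/p*\Z/q)\times\Z\ :\ \chi(g)\equiv n \bmod pq\}.$$
It is thus interpretable in the disjoint union of two decidable structures. For $(p,q)=(2,3)$ the free product is $PSL_2(\Z)$ and the knot group is $B_3$. Replacing $\Z$ by $\Z/12$ gives $SL_2(\Z)$.
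\end{proof}

\end{document}
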